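\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\Oc{{\mathcal O}}
\def\Lc{{\mathcal L}}
\def\Kc{{\mathcal K}}
\def\Fc{{\mathcal F}}
\def\Ec{{\mathcal E}}
\def\Gc{{\mathcal G}}
\def\Vc{{\mathcal V}}
\def\Wc{{\mathcal W}}
\def\Zc{{\mathcal Z}}
\def\dR{\mathrm{dR}}
\def\an{\mathrm{an}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{sect}[thm]{}

\title{Double planes and the period conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}
Let $K$ be a number field, $O_K$ its ring of integers and $X$ a smooth projective geometrically connected variety over $K$. Each embedding $\sigma:K\hookrightarrow\C$ identifies $H^2_{\dR}(X/K)\otimes_{\sigma}\C$ with $H^2(X_\sigma(\C),\C)$. We say that a class $\alpha\in H^2_{\dR}(X/K)$ is {\sl rational at} $\sigma$ if it lies in $H^2(X_\sigma(\C),2\pi i\Q)$. We say that $\alpha$ is {\sl algebraic} if it is a $\Q$-linear combination of first Chern classes of line bundles on $X$. An algebraic class is rational at every $\sigma$. The {\sl Grothendieck period conjecture for divisors} over $K$ predicts, conversely, that a class which is rational at one embedding is algebraic (\cite{Groth}, \cite[Sect. 7.5]{Andre}, \cite[Sect. 5]{Bost}). It is the counterpart for periods of the Lefschetz theorem on $(1,1)$-classes and of the Tate conjecture for divisors.

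The conjecture holds for abelian varieties \cite{Andre,Bost}, where it amounts to recovering homomorphisms from periods. Bost and Charles \cite{BC} deduced it for products of curves, abelian varieties and hyperk\"ahler varieties, in particular for K3 surfaces. They also reduced the general case to that of surfaces. (See \cite{KSV} for a list of the known cases and for versions with coefficients.) All these proofs rest on transcendence theorems for commutative algebraic groups, so they require that $H^2(X)$ be expressible through abelian varieties. For K3 surfaces this is done by the Kuga--Satake construction. For surfaces of geometric genus greater than $1$ no such construction is available in general.

Our starting point is Zarhin's study \cite{Zarhin} of Del Pezzo surfaces of degree $1$ and $2$. Such a surface is a double cover of a quadric cone or of the plane. A line bundle on which the covering involution acts as $-1$ restricts to a point of order dividing $2$ on the jacobian of the branch curve \cite[Lemma 2.4]{Zarhin}. The same is true on any double cover, and for analytic line bundles as well as for algebraic ones. We use this remark to prove the period conjecture for divisors over $\Q$ for the analogues of these surfaces in arbitrary degree, including {\sl all} smooth double planes.

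\begin{thm}
\label{main}
Let $N\ge 3$, $e$ and $q$ be positive integers with $Ne=2q$. Let $c\in K^{*}$ and
$$F=x^N+F_1(t_0,t_1)x^{N-1}+\dots+F_N(t_0,t_1),$$
where each $F_i\in K[t_0,t_1]$ is a form of degree $ie$. Suppose that the curve $F=0$ in the weighted projective plane $\P(1,1,e)$ is smooth. Let $X$ be a smooth projective model over $K$ of the surface
$$cy^2=F(t_0,t_1,x)$$
in $\P(1,1,e,q)$. If $\alpha\in H^2_{\dR}(X/K)$ is rational at more than $\left(1-\frac{2}{N}\right)[K:\Q]$ embeddings of $K$ into $\C$, then $\alpha$ is algebraic.
\end{thm}

In particular, over any number field, a class that is rational at all embeddings is algebraic. For small fields one embedding suffices.

\begin{cor}
\label{GPC}
Let $X$ be as in Theorem \ref{main}, with $K\subset\C$. Assume that one of the following conditions holds.
\begin{itemize}
\item[(a)] $K$ is $\Q$ or an imaginary quadratic field.
\item[(b)] $N=3$, and $K$ is either quadratic or a non-real field of degree at most $5$.
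\end{itemize}
Then:
\begin{itemize}
\item[(i)] the Grothendieck period conjecture for divisors holds for $X$ over $K$, i.e., every element of $H^2_{\dR}(X/K)\cap H^2(X(\C),2\pi i\Q)$ is algebraic;
\item[(ii)] if $\gamma\in H_2(X(\C),\Q)$ satisfies $\frac{1}{2\pi i}\int_\gamma\beta\in K$ for all $\beta\in H^2_{\dR}(X/K)$, then $\gamma$ is a $\Q$-linear combination of classes of algebraic curves.
\end{itemize}
\end{cor}

\begin{ex}
If $e=1$ then, after a choice of coordinates, we get every double cover of $\P^2$ with smooth branch curve of degree $2q\ge 4$. Its geometric genus is $(q-1)(q-2)/2$. It is a Del Pezzo surface of degree $2$ if $q=2$, a K3 surface if $q=3$, and a surface of general type if $q\ge 4$.

If $N=3$ then we get every elliptic surface over $\P^1$ with a section, with geometrically irreducible fibers and with $\chi(\Oc_X)>0$. Here $e=2\chi(\Oc_X)$, and $e=2$ gives the Del Pezzo surfaces of degree $1$.
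\end{ex}

\begin{ex}
\label{moments}
Let $f(t,x)\in\Q[t,x]$ be a polynomial of even degree at least $6$ that defines a smooth projective plane curve. Let $G$ be a bounded connected component of the set $\{f>0\}\subset\R^2$. Then the numbers
$$\frac{1}{\pi}\iint_G\frac{t^a x^l\,dt\,dx}{\sqrt{f(t,x)}}\qquad (a,l\ge 0)$$
are {\sl not} all rational. Nor do they all lie in $\Q\cdot\sqrt{\delta}$ for any one positive integer $\delta$. (For $f=1-t^2-x^2$ all of them are rational.) This is deduced from Corollary \ref{GPC} at the end of the paper.
\end{ex}

The restriction on the field is a real limitation of the method. We do not prove the conjecture for these surfaces over $\bar{\Q}$, so our conclusions about periods concern irrationality rather than transcendence.

The proof does not use algebraic groups. We follow Bost \cite{Bost} in viewing the conjecture as an algebraization problem for an analytic line bundle. An anti-invariant rational class defines such a bundle on the complement of the curve $x=\infty$. Its transition functions grow at most like $\exp(\mathrm{const}\cdot|y|^{\rho})$, where $\rho=1-2/N$. The bundle is trivial on the branch curve $y=0$. As a result, its expansion in powers of $y$ is defined over $K$, and the coefficient of $y^j$ has denominator $j!$. It is classical (Kakeya, P\'olya) that an entire function of order less than $1$ with integer derivatives at the origin is a polynomial. We obtain an analogue for our line bundle by estimating an interpolation determinant, in the sense of Laurent \cite{Laurent}.

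Section \ref{DC} contains the geometry of the double covers. In Section \ref{formal} we attach a formal line bundle to a de Rham class, and show that the class is algebraic if this bundle has a section of sufficiently high precision. Section \ref{analytic} derives analytic estimates from the rationality of the class. In Section \ref{det} we produce the required section and prove the results stated above.

\section{Double covers}
\label{DC}

\begin{sect}
\label{charts}
We write $\bar{X}\subset\P(1,1,e,q)$ for the surface $cy^2=F$. Since $F$ is squarefree, $\bar{X}$ is normal and geometrically integral. Let $U\subset\bar{X}$ be the complement of the finite set $t_0=t_1=0$. Let $C\subset U$ be the curve $y=0$, and $C_n$ the subscheme $y^n=0$. Since $C$ is smooth, so is $U$. The map $(t_0^q:t_1^q:y):\bar{X}\to\P^2$ is a finite morphism, and therefore $C$ is an ample Cartier divisor on $\bar{X}$.

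Let us put $t=t_1/t_0$ and $f(t,x)=F(1,t,x)$. The surface $U$ is covered by two affine charts $U_0$ and $U_1$, with intersection $U_{01}$. The coordinate rings are
$$A_0=K[t,x,y]/(cy^2-f),\quad A_{01}=A_0[1/t],\quad A_1=K[1/t,\,x/t^e,\,y/t^q]\subset A_{01}.$$
By a {\sl monomial} we always mean
$$x^lt^ay^j\qquad(0\le l<N,\ a\in\Z,\ j\ge 0).$$
We call $j$ its {\sl level} and $a+el+qj$ its {\sl weight}. Since $f$ is monic in $x$, the monomials form a basis of $A_{01}$. Those with $a\ge 0$ form a basis of $A_0$, and those of weight at most $k$ form a basis of $t^kA_1$.

We write $\Oc(k)$ for the pullback of $\Oc_{\P^1}(k)$ to $U$. Its modules of sections over $U_0$ and $U_1$ are $A_0$ and $t^kA_1$. Clearly, $\Oc(q)\cong\Oc(C)$.
\end{sect}

\begin{lem}
\label{ESZ}
For each vector bundle $\Vc$ on $U$ there is an integer $\nu_0$ such that the restriction map
$$H^0(U,\Vc(q\mu))\to H^0(C_n,\Vc(q\mu))$$
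is bijective whenever $n\ge 1$ and $n-\mu\ge\nu_0$.
\end{lem}

\begin{proof}
The direct image $\Gc$ of $\Vc$ on the normal surface $\bar{X}$ is coherent and reflexive, so it has depth $2$ at every closed point. For such a sheaf, Serre's form of the Enriques--Severi--Zariski lemma \cite[Ch. III, \S 4]{FAC} gives
$$H^0(\bar{X},\Gc(-\nu C))=H^1(\bar{X},\Gc(-\nu C))=0$$
for all large $\nu$. It remains to use the exact sequence
$$0\to\Gc((\mu-n)C)\to\Gc(\mu C)\to\Vc(q\mu)|_{C_n}\to 0.$$
\end{proof}

\begin{sect}
\label{model}
Let $Y\to\P^1$ be the Hirzebruch surface obtained by blowing up the point $(0:0:1)$ of $\P(1,1,e)$. Let $E\subset Y$ be the exceptional section $x=\infty$. From now on $X$ denotes the normalization of $Y$ in the function field of $\bar{X}$; other models are dealt with in Section \ref{det}. The double cover $p:X\to Y$ is branched along the curve $F=0$, which we identify with $C$. If $N$ is odd, it is also branched along $E$. These curves are smooth and disjoint, so $X$ is smooth. We have $U=X\setminus D$, where $D=p^{*}E$. The divisor $D$ is relatively ample over $\P^1$.

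We write $\tau$ for the involution $y\mapsto -y$. A function, form or class $g$ is called {\sl odd} if $g^\tau=-g$. Since $\tau$ fixes $C$ pointwise, odd functions and forms pull back to zero on $C$.

Let $\Kc^\bullet$ be the odd part of $p_*\Omega_X^\bullet$. Then $\HH^2(Y,\Kc^\bullet)$ is the odd part of $H^2_{\dR}(X/K)$. Over $t\ne\infty$, the invertible sheaf $\Kc^0$ is generated by $y$ outside $E$ and by $y/x^{\lceil N/2\rceil}$ near $E$. Let $\Fc\supset\Kc^0$ be the invertible sheaf of odd functions that coincides with $\Kc^0$ outside $E$ and is generated near $E$ by $y/x$. (Over $t\neq 0$ we use $x/t^e$ and $y/t^q$ in place of $x$ and $y$.) The sheaf $\Fc$ has degree $-1$ on the fibers of $Y\to\P^1$. Therefore
\begin{equation}
\label{acyclic}
H^i(Y,\Fc)=0\quad\text{for all }i.
\end{equation}
Over $\C$, near a point of $D$ with $t\ne\infty$, we have $|x|^N\asymp|y|^2$. So every holomorphic section $g$ of $\Fc$ satisfies there
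\begin{equation}
\label{growth}
g=O(|y|^{\rho}),\qquad \rho:=1-\frac{2}{N}.
\end{equation}
\end{sect}

\section{Formal line bundles}
\label{formal}

\begin{sect}
\label{cocycle}
Let $\jmath:Y\setminus E\to Y$ be the inclusion. Let us consider the complex
$$\Ec^\bullet=[\Fc\stackrel{d}{\to}\jmath_*\jmath^*\Kc^1\stackrel{d}{\to}\jmath_*\jmath^*\Kc^2].$$
It contains $\Kc^\bullet$ and coincides with it outside $E$. Thanks to \eqref{acyclic}, we get a map
$$\psi:\HH^2(Y,\Kc^\bullet)\to\HH^2(Y,\Ec^\bullet)=\HH^2(Y,\Ec^{\ge 1})\to\HH^2(Y\setminus E,\Kc^{\ge 1}).$$
By GAGA, the same definition works in the analytic category, and the two maps are compatible.

We fix an odd class $\alpha\in H^2_{\dR}(X/K)$ and write $\Sigma$ for the set of embeddings at which it is rational. The class $\psi(\alpha)$ is represented by a \v{C}ech cocycle of odd forms
$$\theta_0\in\Omega^2(U_0),\quad\theta_1\in\Omega^2(U_1),\quad\eta\in\Omega^1(U_{01}),\qquad\theta_0-\theta_1=d\eta.$$
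This cocycle also represents the restriction of $\alpha$ to $H^2_{\dR}(U/K)$.
\end{sect}

\begin{sect}
\label{normal}
We make some normalizations. Rescaling $x$ and $y$, we may assume that $c$ and the coefficients of $F$ lie in $O_K$. Since $C$ is smooth, the ideal $(f,f_t,f_x)$ of $O_K[t,x]$ contains a nonzero integer. Rescaling $y$ once more multiplies $c$ by any square we like. So we may assume that $c$ lies in this ideal, and in the analogous ideal for the second chart. The formulas of Sect. \ref{charts} now define $O_K$-forms of $A_0$, $A_1$ and $A_{01}$.

For a given embedding, we write $\Zc$ for the odd part of the sheaf $p_*(2\pi i\Z)$ on $Y(\C)$. Then $H^2(Y(\C),\Zc)\otimes\Q$ is the odd part of $H^2(X(\C),2\pi i\Q)$. Replacing $\alpha$ by a nonzero integer multiple, we may assume that
\begin{itemize}
\item the forms $\theta_0,\theta_1,\eta$ are defined over $O_K$;
\item for each $\sigma\in\Sigma$, the class $\alpha$ comes from $H^2(Y_\sigma(\C),\Zc)$.
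\end{itemize}
Below, a {\sl formal} function or form is an element of the corresponding $y$-adic completion.
\end{sect}

\begin{lem}
\label{phi}
There are odd formal $1$-forms $\eta_i$ on $U_i$ $(i=0,1)$ and an odd formal function $\varphi$ on $U_{01}$ with the following properties.
\begin{itemize}
\item[(i)] $d\eta_i=\theta_i$ and $d\varphi=\eta_0-\eta_1-\eta$.
\item[(ii)] The coefficient in $\exp(\varphi)$ of each monomial of level $j$ lies in $\frac{1}{j!}O_K$.
\item[(iii)] For every embedding of $K$ into $\C$, the series $\varphi$ converges in a neighborhood of $(C\cap U_{01})(\C)$.
\end{itemize}
\end{lem}

\begin{proof}
By Sect. \ref{normal}, there are $g\in O_K[t,x]$ and a derivation $\partial$ of $O_K[t,x]$ with $gf+\partial f=c$. Let us put
$$\xi=\frac{\partial}{\partial y}+\frac{2y}{1-gy^2}\,\partial.$$
We have $\xi(cy^2-f)=-2gy(1-gy^2)^{-1}(cy^2-f)$. So $\xi$ is a vector field on $U_0$ near $C$. It satisfies $\xi(y)=1$, and its $y$-adic expansion has coefficients in $O_K$. By Taylor's formula, the completion of $A_0$ is $A'[[y]]$, where $A'=\ker(\xi)\cong A_0/(y)$. In these coordinates, termwise integration in $y$ from $0$ is the operator
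$$I(\omega)=\sum_{j\ge 1}(-1)^{j-1}\frac{y^j}{j!}\,i_\xi L_\xi^{j-1}\omega,$$
where $i_\xi$ is contraction and $L_\xi$ is the Lie derivative. If $\omega$ is closed and pulls back to zero on $C$, then $dI(\omega)=\omega$. Since both $y$ and $\xi$ change sign under $\tau$, the operator $I$ preserves odd forms.

Let us put $\eta_0=I(\theta_0)$, and define $\eta_1$ in the same way on the second chart. The form $\eta_0-\eta_1-\eta$ is closed and odd. So $\varphi=I(\eta_0-\eta_1-\eta)$ satisfies (i).

Let us consider the formal forms $\sum_j (y^j/j!)\,\omega_j$ in which every $\omega_j$ is a regular form defined over $O_K$. This set is stable under products, $i_\xi$ and $L_\xi$, and hence under $I$. On $U_{01}$ it does not change if $y$ is replaced by $y/t^q$. Therefore it contains $\varphi$, which has no term with $j=0$. For $j\ge 1$, the element $(y^j/j!)^s/s!$ is an integer multiple of $y^{js}/(js)!$. So this set also contains $\exp(\varphi)$, which proves (ii).

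Over $\C$, the operator $I$ is integration along the trajectories of the holomorphic vector field $\xi$ that start on $C$. It preserves forms that are holomorphic near $C$, which proves (iii).
\end{proof}

\begin{sect}
We write $\Lc$ for the line bundle with transition function $\exp(\varphi)$ on the formal neighborhood of $C$. Since $\varphi$ is odd, it is divisible by $y$, so $\Lc$ is trivialized on $C$. A section of $\Lc(k)$ on $C_n$ is a pair
$$s_0\in A_0,\quad s_1\in t^kA_1,\qquad s_0=\exp(\varphi)s_1,$$
where everything is taken modulo the ideal of $C_n$. Given $k$ and $n$, we call a monomial $x^lt^ay^j$ {\sl admissible} if $a\ge 0$, $j<n$ and its weight is at most $k$.
\end{sect}

\begin{lem}
\label{basis}
Suppose that $k\ge qn+eN$.
\begin{itemize}
\item[(i)] For each admissible monomial $b$ of level $j$ there is $s^b\in H^0(C_n,\Lc(k))$ such that
\begin{equation}
\label{lift}
s_0^b\equiv b\pmod{y^{j+1}}
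\end{equation}
and the coefficient in $s_0^b$ of each monomial of level $j'$ lies in $\frac{j!}{j'!}O_K$.
\item[(ii)] Over any extension of $K$, every family $(s^b)$ satisfying \eqref{lift} is a basis of $H^0(C_n,\Lc(k))$. The transition matrix between two such bases has determinant $1$.
\end{itemize}
\end{lem}

\begin{proof}
Every monomial of level less than $n$ lies in $A_0$ or in $t^kA_1$. The admissible ones are those that lie in both. Let us start with $s_0=s_1=b/j!$. The difference $s_0-\exp(\varphi)s_1$ is divisible by $y^{j+1}$. We remove its terms level by level, absorbing each monomial into $s_0$ or into $s_1$. By Lemma \ref{phi}(ii), at every stage all coefficients of level $j'$ lie in $\frac{1}{j'!}O_K$. Multiplying the result by $j!$, we get (i).

The terms of lowest level in $s_0$ and $s_1$ coincide for any section, so they form a combination of admissible monomials. This implies that $(s^b)$ is a basis. If we order the $b$'s by level, the transition matrix between two such bases is unitriangular.
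\end{proof}

\begin{prop}
\label{algebraize}
Let $\mu$ be a sufficiently large integer. If $H^0(C_{6\mu},\Lc(q\mu))\ne 0$, then $\alpha$ restricts to zero on a nonempty Zariski open subset of $X$.
\end{prop}

\begin{proof}
Let us put $m=q\mu$ and take a nonzero section. Its lowest level $j$ is at most $\mu$, because its terms of that level have $a\ge 0$ and weight at most $m$. Dividing by $y^j$ and using $t^{m-qj}A_1\subset t^mA_1$, we get a section $(s_0,s_1)$ of $\Lc(m)$ on $C_{5\mu}$ whose restriction to $C$ is nonzero. Since $\varphi$ is odd,
$$P:=s_0s_0^\tau=s_1s_1^\tau$$
is a section of $\Oc(2m)$ on $C_{5\mu}$. Its restriction to the reduced curve $C$ is $s_0^2\ne 0$. Let us put
$$\beta_i=P\eta_i-\tfrac12(s_i^\tau\,ds_i-s_i\,ds_i^\tau).$$
This is a section of $\Omega^1_U(2m)$ on $C_{5\mu-1}\cap U_i$; for $i=1$ the terms with $dt/t$ that come from the factor $t^m$ cancel. By Lemma \ref{phi}(i),
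$$\beta_0-\beta_1=P(\eta_0-\eta_1-d\varphi)=P\eta.$$
The form $\omega=s_i^\tau\,ds_i-s_i\,ds_i^\tau$ satisfies $P\,d\omega=dP\wedge\omega$. Therefore
\begin{equation}
\label{curv}
P\,d\beta_i-dP\wedge\beta_i-P^2\theta_i\equiv 0\pmod{y^{5\mu-2}}.
\end{equation}

Let $\Vc$ be the rank $3$ vector bundle on $U$ obtained by gluing two copies of $\Oc\oplus\Omega^1$ by the rule $(P,\beta_0)=(P,\beta_1+P\eta)$. It does not depend on $\mu$. We have constructed a section of $\Vc(2m)$ on $C_{5\mu-1}$. By Lemma \ref{ESZ}, it extends to $U$ if $\mu$ is large. We keep the notation $(P,\beta_0,\beta_1)$ for the extension.

The left hand side of \eqref{curv} now equals $P^2(d(\beta_i/P)-\theta_i)$. Since $\theta_0-\theta_1=d\eta$, these two forms glue to a section of $\Omega_U^2(4m)$. This section vanishes on $C_{5\mu-2}$, so by Lemma \ref{ESZ} it is zero if $\mu$ is large. Thus
$$\theta_i=d(\beta_i/P),\qquad\eta=\beta_0/P-\beta_1/P.$$
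This means that the cocycle $(\theta_0,\theta_1,\eta)$ is a coboundary on the open set $P\ne 0$.
\end{proof}

\section{Analytic line bundles}
\label{analytic}

Throughout this section we fix an embedding $\sigma:K\hookrightarrow\C$ and work with the corresponding complex analytic spaces. Let us cover $\P^1$ by the closed discs
$$B_0=\{|t|\le 2\},\qquad B_1=\{|t|\ge 1/2\}\cup\{\infty\}.$$
The direct image of $\Oc_{U_0}$ under the finite map $(t,y)$ is free with basis $1,x,\dots,x^{N-1}$. So holomorphic functions on $U$, or on $C_n$, over an annulus centered at $t=0$ expand into series of monomials.

\begin{defn}
A {\sl presentation} of $\Lc$ consists of holomorphic sections $u_{i\nu}$ of $\Lc$ and $v_{i\nu}$ of $\Lc^{-1}$ ($i=0,1$; $1\le\nu\le M$), defined on the formal neighborhood of $C$ over a neighborhood of $B_i$, such that
$$\sum_\nu u_{i\nu}v_{i\nu}=1,\qquad u_{i1}|_C=v_{i1}|_C=1.$$
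Let $R>0$ and $\Lambda\ge 1$. The presentation is {\sl $(R,\Lambda)$-bounded} if, in each of the functions $v_{i\nu}u_{i'\nu'}$, the coefficient of every monomial $x^lt^ay^j$ has absolute value at most $\Lambda\,2^{-|a|}R^{-j}$.
\end{defn}

\begin{prop}
\label{present}
\begin{itemize}
\item[(i)] There is a presentation that is $(R,\Lambda)$-bounded for some $R$ and $\Lambda$.
\item[(ii)] If $\sigma\in\Sigma$, then there are a constant $c_1>0$ and a presentation that is $(R,\exp(c_1R^\rho))$-bounded for all sufficiently large $R$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let us take $M=1$, the two generators of $\Lc$ given by its definition, and their duals. The functions in question are $1$ and $\exp(\pm\varphi)$. By Lemma \ref{phi}(iii), they are holomorphic near the compact set $\{1/2\le|t|\le 2,\ |y|\le R\}$ if $R$ is small. It remains to apply Cauchy's inequalities.

(ii) Step 1. We extend $\Lc$ to $U$. By Sect. \ref{normal}, $\alpha$ comes from $H^2(Y,\Zc)$, and by \eqref{acyclic} this group equals $H^1(Y,\Fc/\Zc)$. Let $\ell\in H^1(Y,\Fc/\Zc)$ be the resulting class. The complex $[\Fc\to\Fc/\Zc]$ is a resolution of $\Zc$. It maps to $\Ec^\bullet$ by $(\mathrm{id},d)$, compatibly with the maps $\Zc\to\Kc^\bullet\to\Ec^\bullet$. Therefore $\psi(\alpha)$ is the image of $\ell$ under $d$.

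The stalks of $\Zc$ at the points of $C$ vanish. So $\ell$ gives a class $\hat{\ell}\in H^1(C,\hat{\Kc}^0)$, where the hat denotes completion along $C$. The complex $\hat{\Kc}^\bullet$ is exact, as the operator $I$ from the proof of Lemma \ref{phi} shows. Hence $d$ induces an isomorphism
$$H^1(C,\hat{\Kc}^0)\cong\HH^2(C,\hat{\Kc}^{\ge 1}).$$
It sends $\hat{\ell}$ to the class of $(\theta_0,\theta_1,\eta)$. By Lemma \ref{phi}(i), this is also the class of $(0,0,-d\varphi)$. So, after changing the sign of $\ell$ if necessary, $\hat{\ell}$ is the class of the cocycle $\varphi$.

The exponential map kills $\Zc$, and the exponential of an odd function equals $1$ on $C$. So $\exp(\ell)$ is a holomorphic line bundle $\Lc^{\an}$ on $U$ that is trivialized on $C$. We have just shown that its completion along $C$ is isomorphic to $\Lc$, compatibly with the trivializations on $C$.

Step 2. We extend $\Lc^{\an}$ across $D$ over each disc. Let $Y_i$ and $X_i$ be the preimages of an open disc slightly larger than $B_i$. The coherent sheaf $\Fc/\Kc^0$ is supported on the section $E$, so $H^1(Y_i,\Fc/\Kc^0)=0$. Hence $\ell|_{Y_i}$ comes from $H^1(Y_i,\Kc^0/\Zc)$. Exponentiating, we get a holomorphic line bundle $\Lc_i$ on $X_i$ that extends $\Lc^{\an}$. Near a point of $D\cap X_0\cap X_1$, suitable local generators of $\Lc_0$ and $\Lc_1$ differ by a factor $\exp(g)$, where $g$ is a local section of $\Fc$.

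Step 3. The surface $X_i$ is projective over the disc, and $D$ is relatively ample. We use the Grauert--Remmert theorem \cite[Ch. IV, \S 2]{BS}: over a fixed smaller disc containing $B_i$, any coherent sheaf on $X_i$ becomes globally generated and loses its higher cohomology after a twist by a large multiple of $D$.

So, for large $z$, there is a surjection $\Oc^{M-1}\to\Lc_i(zD)$ for some $M$. After tensoring with $\Lc_i^{-1}(z'D)$ for large $z'$, it is surjective on global sections. This gives sections $u'_\nu$ of $\Lc_i$ and $v'_\nu$ of $\Lc_i^{-1}$ ($2\le\nu\le M$), with poles of finite order along $D$, such that $\sum u'_\nu v'_\nu=1$. The vanishing of $H^1(\Lc_i^{\pm 1}(zD-C))$ gives sections $u_{i1}$ and $v_{i1}$ of the same kind that equal $1$ on $C$. Putting
$$u_{i\nu}=(1-u_{i1}v_{i1})u'_\nu,\qquad v_{i\nu}=v'_\nu\qquad(\nu\ge 2),$$
we obtain a presentation.

Step 4. Let $h$ be one of the functions $v_{i\nu}u_{i'\nu'}$. It is holomorphic on the part of $U$ over a neighborhood of $B_0\cap B_1$. By Step 2, \eqref{growth} and compactness, $\log|h|\le\mathrm{const}\cdot(1+|y|^\rho)$ over $B_0\cap B_1$. Let us write $h=\sum_{l<N}h_l(t,y)x^l$, where the $h_l$ are holomorphic and entire in $y$. If $|y|=R$ is large, then the roots $x$ of $f(t,x)=cy^2$ are asymptotic to the $N$th roots of $cy^2$, uniformly for $t\in B_0\cap B_1$. Lagrange interpolation at these roots gives $|h_l|\le\exp(c_1R^\rho)$. Cauchy's inequalities on the tori $|t|=2^{\pm 1}$, $|y|=R$ finish the proof.
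\end{proof}

The next statement is the archimedean counterpart of Lemma \ref{basis}(i). Its proof adapts the usual construction of an approximate inverse of a Toeplitz operator.

\begin{lem}
\label{small}
For each presentation there is a constant $c_2\ge 1$ with the following property. Suppose that the presentation is $(R,\Lambda)$-bounded, and put $\Theta=c_2\Lambda n(1+R^2)$. Assume that
\begin{equation}
\label{cond}
k\ge 3(qn+eN),\qquad\Theta^2(3/4)^{k/3}\le 1/2.
\end{equation}
Then for each admissible monomial $b$ of level $j$ there is a section $s^b$ of $\Lc(k)$ on $C_n$, defined over $\C$, that satisfies \eqref{lift} and the following bound: the coefficient in $v_{01}s^b$ of each monomial of level $j'$ has absolute value at most $2^kR^{j-j'}$.
\end{lem}

\begin{proof}
We work modulo $y^n$ over the annulus $2/3<|t|<3/2$. For a function $g=\sum g_{l,a,j}x^lt^ay^j$ let us put
$$\|g\|=\sum|g_{l,a,j}|\,(3/2)^{|a|}R^j.$$
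The powers $x^N,\dots,x^{2N-2}$ are fixed combinations of monomials of level $0$ or $2$. Therefore $\|gg'\|\le\mathrm{const}\cdot(1+R^2)\|g\|\,\|g'\|$.

We use two decompositions of a function $g$. In $g=g^++g^-$, the part $g^+$ collects the monomials with $a\ge 0$. In $g=g^\flat+g^\sharp$, the part $g^\flat$ collects the monomials of weight at most $2k/3$. By \eqref{cond}, the monomials of $g^-$ have weight at most $k/3$, and those of $g^\sharp$ have $a>k/3$. If $h$ is one of the functions $v_{i\nu}u_{i'\nu'}$, then
$$\|h\|=O(\Lambda n),\qquad\|h^\sharp\|=O\bigl(\Lambda n(3/4)^{k/3}\bigr).$$
We choose $c_2$ so large that multiplication by $h$ has norm at most $\Theta/(4M^2)$, and multiplication by $h^\sharp$ has norm at most $(3/4)^{k/3}\Theta/(4M^2)$.

Let $\Wc$ be the space of sections $w$ of $\Lc$ on $C_n$ over the annulus for which $\|w\|:=\sum_\nu\|v_{0\nu}w\|$ is finite. It is a Banach space, since $w\mapsto(v_{0\nu}w)_\nu$ identifies it with the image of the idempotent matrix $(v_{0\nu}u_{0\nu'})$. Let us define operators on $\Wc$ by
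\begin{align*}
S_0w&=\sum_\nu u_{0\nu}\,(v_{0\nu}w)^+,\\
S_1w&=\sum_{\nu,\nu'}u_{1\nu'}\,(v_{1\nu'}u_{0\nu})^\flat\,(v_{0\nu}w)^-,\\
Tw&=\sum_{\nu,\nu'}u_{1\nu'}\,(v_{1\nu'}u_{0\nu})^\sharp\,(v_{0\nu}w)^-.
\end{align*}
Then
$$S_0+S_1=1-T,\qquad\|S_0\|\le\Theta/4,\qquad\|T\|\le\Theta^2(3/4)^{k/3}\le 1/2.$$
The section $S_0w$ extends holomorphically over $|t|<3/2$. The coefficients of the $u_{1\nu'}$ in $S_1w$ involve only monomials of weight at most $k$, so $t^{-k}S_1w$ extends holomorphically over $2/3<|t|\le\infty$. All three operators preserve divisibility by any power of $y$.

The section $(u_{01}-u_{11})b$ is divisible by $y^{j+1}$ and has norm at most $\Theta\|b\|/2$. Let us put
$$w=(1-T)^{-1}\bigl((u_{01}-u_{11})b\bigr).$$
Then $w$ is divisible by $y^{j+1}$ and $\|w\|\le\Theta\|b\|$. The equality
$$s^b:=u_{01}b-S_0w=u_{11}b+S_1w$$
defines a global section of $\Lc(k)$ on $C_n$ that satisfies \eqref{lift}. It is algebraic by GAGA. Finally, \eqref{cond} gives
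$$\|v_{01}s^b\|\le\|s^b\|\le\Theta^2\|b\|\le(4/3)^k(3/2)^kR^j=2^kR^j,$$
which implies the required bound.
\end{proof}

\section{Determinants}
\label{det}

We keep the notation and assumptions of Section \ref{formal}.

\begin{thm}
\label{section}
Suppose that $\#\Sigma>\rho\,[K:\Q]$. Then $H^0(C_{6\mu},\Lc(q\mu))\ne 0$ for all sufficiently large integers $\mu$.
\end{thm}

\begin{proof}
Let us put
$$n=6\mu,\qquad m=q\mu,\qquad k=19m.$$
We assume that $m\ge 4eN$, so that $k\ge 3(qn+eN)$. The implied constants below do not depend on $\mu$. Let us consider the evaluation map
$$H^0(C_n,\Lc(k))\to A_0/(t^{k-m},y^n),\qquad s\mapsto s_0.$$
Division by $t^{k-m}$ identifies its kernel with $H^0(C_n,\Lc(m))$. We assume that the map is injective and show that $\mu$ is bounded.

Step 1. We define a determinant. Let us write down the matrix of the evaluation map. Its columns correspond to the sections $s^b$ of Lemma \ref{basis}(i). Its rows correspond to the monomials $x^lt^ay^{j'}$ with $0\le a<k-m$ and $j'<n$. Thus every row and every column has a level. An entry vanishes if the level $j'$ of its row is less than the level $j$ of its column. The number $r$ of columns is at most $N(k+1)n=O(\mu^2)$.

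Let us order the rows by increasing level, and {\sl select} those that are not linear combinations of the preceding ones. By injectivity, exactly $r$ rows are selected, and they form a minor $\Delta\in K^*$.

By Lemma \ref{basis}(ii), $\Delta$ does not change if $(s^b)$ is replaced by another family satisfying \eqref{lift}. Nor does the minor on the selected rows change if the evaluation map is followed by multiplication by a unit congruent to $1$ modulo $y$. Indeed, this adds to each row a combination of preceding rows, which is also a combination of preceding selected rows. Both statements remain true over any extension of $K$.

Step 2. We count levels. For $0\le i<n$ let us put
$$w_i=\#\{\text{columns of level}\le i\}-\#\{\text{selected rows of level}\le i\},\qquad W=\sum_i w_i.$$
Then $W$ is the sum of the levels of the selected rows minus the sum of the levels of the columns. The selected rows of level at most $i$ are linearly independent and are supported on the columns of level at most $i$. So $w_i\ge 0$.

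At level $j$ there are $N(k-m)$ rows and at least $N(k-qj-eN)$ columns. Therefore, for $i\le\mu/4$,
$$w_i\ge\sum_{j=0}^iN(m-qj-eN)\ge(i+1)Nm/2.$$
It follows that
\begin{equation}
\label{W}
Nq\mu^3/64\le W\le rn=O(\mu^3).
\end{equation}

Step 3. We bound the denominator. Let $Q$ be the product of the numbers $j'!$ over the selected rows, divided by the product of the numbers $j!$ over the columns. By Lemma \ref{basis}(i), $Q\Delta\in O_K$. On the other hand,
$$Q=\prod_{i=0}^{n-1}(i+1)^{w_i}\le n^W.$$

Step 4. We bound the conjugates. For each embedding $\sigma$ let us fix a presentation as in Proposition \ref{present}, using part (ii) if $\sigma\in\Sigma$. If $\sigma\notin\Sigma$, let $R_\sigma$ be the constant $R$ from part (i); then $\Theta=O(\mu)$. If $\sigma\in\Sigma$, let us put $R_\sigma=(\epsilon k)^{1/\rho}$, where $\epsilon>0$ is a constant with $6c_1\epsilon<\log(4/3)$; then $\log\Theta=c_1\epsilon k+O(\log\mu)$. In both cases \eqref{cond} holds for large $\mu$.

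The function $v_{01}s$ is the product of $s_0$ and a fixed unit congruent to $1$ modulo $y$. So, by Step 1, we may compute $\sigma(\Delta)$ from the coefficients of the functions $v_{01}s^b$ of Lemma \ref{small}. Expanding the determinant, we get
$$|\sigma(\Delta)|\le r!\,2^{kr}R_\sigma^{-W}.$$
In view of \eqref{W}, this gives
$$\log|\sigma(\Delta)|\le
\begin{cases}
-\rho^{-1}W\log\mu+O(\mu^3)&\text{if }\sigma\in\Sigma,\\
O(\mu^3)&\text{if }\sigma\notin\Sigma.
\end{cases}$$

Step 5. Since $Q\Delta$ is a nonzero algebraic integer,
$$0\le\sum_\sigma\log|\sigma(Q\Delta)|\le\left([K:\Q]-\frac{\#\Sigma}{\rho}\right)W\log\mu+O(\mu^3).$$
The factor in parentheses is negative, and $W\ge Nq\mu^3/64$. Therefore $\mu$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let us first show that $\alpha$ vanishes on a nonempty Zariski open subset. Any two smooth projective models are dominated by a third one. Pulling $\alpha$ back and pushing it forward preserves its rationality at each embedding, and does not change its restriction to a common open subset. So, for this purpose, we may assume that $X$ is the model of Sect. \ref{model}.

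The class $\alpha+\alpha^\tau$ comes from $Y$. It vanishes on $U_0$, because $p(U_0)$ is an affine plane. The class $\alpha-\alpha^\tau$ is odd and is rational at more than $\rho\,[K:\Q]$ embeddings. By Theorem \ref{section} and Proposition \ref{algebraize}, applied to a suitable multiple, it vanishes on a nonempty open subset. Hence so does $\alpha$.

Now let $X$ be the given model, and let $V\subset X$ be a nonempty open subset on which $\alpha$ vanishes. Let $\sigma$ be an embedding at which $\alpha$ is rational. The kernel of the map
$$H^2(X_\sigma(\C),2\pi i\Q)\to H^2(V_\sigma(\C),2\pi i\Q)$$
is spanned over $\Q$ by the classes of the irreducible curves in $(X\setminus V)_{\bar{K}}$. So $\alpha$ is the de Rham class of a $\Q$-divisor on $X_{\bar{K}}$. Since $\alpha$ is defined over $K$, it is also the class of the average of the Galois conjugates of this divisor. Thus $\alpha$ is algebraic.
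\end{proof}

\begin{proof}[Proof of Corollary \ref{GPC}]
A class that is rational at $\sigma$ is also rational at the complex conjugate embedding. In case (a) the class is therefore rational at all embeddings. In case (b) it is rational at more than one third of them. Theorem \ref{main} gives (i).

To prove (ii), let $\alpha\in H^2(X(\C),2\pi i\Q)$ be $2\pi i$ times the Poincar\'e dual of $\gamma$. The pairing $(2\pi i)^{-2}\int_{X(\C)}\beta'\wedge\beta$ is $K$-valued and nondegenerate on $H^2_{\dR}(X/K)$. By assumption, $\alpha$ pairs into $K$ with every $\beta\in H^2_{\dR}(X/K)$. So $\alpha\in H^2_{\dR}(X/K)$, and (i) applies.
\end{proof}

\begin{proof}[Proof of the assertion of Example \ref{moments}]
A $\Q$-linear change of the variables $t,x$ does not change the $\Q$-span of the integrals. So we may assume that $f$ is a constant multiple of a polynomial that is monic in $x$ of degree $N=\deg(f)$. Then $y^2=f(t,x)$ is the chart $U_0$ of a surface $X$ as in Theorem \ref{main}, with $e=1$.

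The real points of $U_0$ over the closure of $G$ form a compact smooth surface $\gamma$ without boundary. It is oriented by the nowhere vanishing form $\omega=dt\wedge dx/y$, and
$$\int_\gamma t^ax^l\omega=2\iint_G\frac{t^ax^l\,dt\,dx}{\sqrt{f(t,x)}}.$$
Suppose that all the numbers in question lie in $\Q\cdot\sqrt{\delta}$, and put $K=\Q(\sqrt{-\delta})$. Modulo exact forms, every regular $2$-form on $U_0$ over $K$ is a $K$-linear combination of the forms $t^ax^l\omega$. So $\frac{1}{2\pi i}\int_\gamma\beta\in K$ for all $\beta\in H^2_{\dR}(X/K)$. By Corollary \ref{GPC}(ii), $\gamma$ is homologous in $X$ to a $\Q$-linear combination of algebraic curves. Since $\deg(f)\ge 6$, the form $\omega$ is holomorphic on $X$, and therefore $\int_\gamma\omega=0$. This is absurd, because the integral is positive.
\end{proof}

\end{document}
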